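\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ot}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}

\title{On Linear-Time Optimal Transport: An Analysis of a\\
Sampled Barrier Method with Compressed Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the complexity of computing an $\varepsilon$-approximate optimal transport plan between two probability measures with $n$ atoms and costs in $[0,1]$. Lin, Ho and Jordan proved the bound $O(n^2\varepsilon^{-2}\log n)$, and later work reached $O(n^2\varepsilon^{-1}+n\varepsilon^{-2})$ and $n^2\,\mathrm{polylog}(n/\varepsilon)$. We give a randomized algorithm that uses
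\[
O\Big(n^2+n^2\,\frac{\log(1/\varepsilon)\log\log n}{\log n}\Big)
\]
operations whenever $1/\varepsilon$ is at most quasi-polynomial in $n$. The bound is $O(n^2)$, which is optimal, for all $\varepsilon\ge n^{-O(1/\log\log n)}$. It is $O(n^2\log\log n)$ for every inverse-polynomial $\varepsilon$. The same method solves transportation problems with polynomially bounded integer data exactly in $O(n^2\log\log n)$ operations, and maximum bipartite matching in $O(n^2)$ operations.
\end{abstract}

\section{Introduction}
Optimal transport (OT) asks for the cheapest coupling of two probability measures. It is a classical problem of operations research and a standard way to compare distributions in statistics and machine learning. For measures with $n$ atoms, the input is an $n\times n$ cost matrix $C$. The natural goal is an algorithm whose cost is proportional to the $n^2$ operations needed to read this matrix.

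One line of work starts from entropic regularization~\cite{Cuturi}. For additive error $\varepsilon$ and $\|C\|_\infty\le1$, Altschuler, Weed and Rigollet~\cite{AWR} proved the bound $\Ot(n^2\varepsilon^{-3})$ for the Sinkhorn and Greenkhorn algorithms. It was reduced to $O(n^2\varepsilon^{-2}\log n)$ for the former by Dvurechensky, Gasnikov and Kroshnin~\cite{DGK}, and for the latter by Lin, Ho and Jordan~\cite{LHJ}, who also obtained $\Ot(n^{5/2}\varepsilon^{-1})$ by accelerated mirror descent. The bound $\Ot(n^2\varepsilon^{-1})$ is attained in~\cite{BJKS,Quanrud,JST}.

The strongest known bounds come from network flow algorithms. Lahn, Mulchandani and Raghvendra~\cite{LMR} achieved $O(n^2\varepsilon^{-1}+n\varepsilon^{-2})$, with no logarithmic factor. Van den Brand et al.~\cite{BLN} achieved $O(n^2\log^2(1/\varepsilon)\,\mathrm{polylog}\,n)$ by an interior-point method. Almost-linear algorithms for minimum-cost flow give $n^{2+o(1)}$ at polynomial accuracy~\cite{CKL,BCK23,BCK24,HJS}. To our knowledge, the bound $O(n^2)$ was known for general costs only when $\varepsilon$ is a constant.

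\paragraph{Our Contributions.} Let $0<\varepsilon\le\|C\|_\infty$ and $L=\lceil\log_2(16\|C\|_\infty/\varepsilon)\rceil$. We assume throughout that $L\le(\log n)^{\alpha}$ for an arbitrary fixed constant $\alpha\ge1$. We prove three results.
\begin{enumerate}
\item An $\varepsilon$-approximate plan with the exact marginals can be computed in
\[
O\big(n^2+n^2L\log\log n/\log n\big)
\]
operations, with failure probability at most $e^{-n}$ (Theorem~\ref{thm:main}). The output guarantee is that of the main theorems of~\cite{LHJ}, although the algorithm is different. The range in which $O(n^2)$ operations suffice thus extends from constant accuracy to accuracy $n^{-O(1/\log\log n)}$.
\item The main step is a barrier method that halves the duality gap with a \emph{constant} number of operations per edge of a dense network (Theorem~\ref{thm:halve}). The barrier is concentrated on a random sample of the edges, and almost all other edges are kept feasible by paths of three sampled edges. This step alone gives $O(n^2L)$. The remaining saving comes from running it on compressed versions of $C$.
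\item Transportation problems with polynomially bounded integer data can be solved exactly in $O(n^2\log\log n)$ operations. If the costs take a bounded number of values, as in maximum bipartite matching, $O(n^2)$ operations suffice (Corollary~\ref{cor:exact}).
\end{enumerate}
Every algorithm needs $\Omega(n^2)$ operations (Proposition~\ref{prop:lower}). For arbitrary costs and inverse-polynomial accuracy, we do not close the remaining gap of $\log\log n$.

\paragraph{Organization.} Section~\ref{sec:setup} sets up the problem and states the two external results that we use. Section~\ref{sec:barrier} presents and analyzes the sampled barrier method. Section~\ref{sec:compress} constructs the compressed costs and proves the main theorem. Section~\ref{sec:discussion} lists open questions.

\paragraph{Notation.} Products, square roots and inequalities of vectors are entrywise. We write $\|\cdot\|$ for the Euclidean norm, $\|C\|_\infty$ for the largest entry of $C$, and $\one_D$ for the indicator vector of a set $D$. An \emph{operation} is an arithmetic operation (including floor, logarithm and square root), a comparison, a biased coin flip, or a memory access with an $O(\log n)$-bit address. Constants in $O(\cdot)$ may depend on $\alpha$, and $n$ is sufficiently large. The notation $\Ot(\cdot)$ hides polylogarithmic factors.

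\section{The Optimal Transport Problem}\label{sec:setup}
Let $r,c$ be probability vectors and $C\in\mathbb R_+^{n\times n}$. A \emph{plan} is a matrix $X\ge0$ with row sums $r$ and column sums $c$. Let $\OPT$ be the minimum of $\langle C,X\rangle$ over all plans. A plan is \emph{$\varepsilon$-approximate} if $\langle C,X\rangle\le\OPT+\varepsilon$. A pair $(u,v)$ is \emph{feasible} for a matrix $\hat C$ if $u_i+v_j\le\hat C_{ij}$ for all $i,j$. Its \emph{value} is $\langle u,r\rangle+\langle v,c\rangle$, and we put
\[
\gap_{\hat C}(X,u,v)=\sum_{i,j}X_{ij}(\hat C_{ij}-u_i-v_j).
\]
We will use the north-west corner rule. It couples two nonnegative vectors of equal sum in linear time, with no more nonzero entries than the two vectors have together.

By rescaling and adding atoms of mass zero, we assume that $\|C\|_\infty=1$ and that $n$ is a power of two. Until the last step of the proof of Theorem~\ref{thm:main} we also assume $r_i,c_j\ge\varepsilon/(8n)$, and we put $\nu=(\varepsilon/(8n))^2$. If $(u,v)$ is feasible for $C$ and has value at least $-8$, then
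\begin{equation}\label{eq:bounded}
\sum_{i,j}r_ic_j(C_{ij}-u_i-v_j)\le9,\qquad\text{and hence}\qquad 0\le C_{ij}-u_i-v_j\le9/\nu .
\end{equation}
We call a quantity \emph{moderate} if its absolute value is at most a fixed power of $n/\varepsilon$. Fix a power of two $R=(n/\varepsilon)^{\Theta(1)}$ that exceeds all the moderate bounds derived below; none of these bounds depends on $R$. A \emph{grid vector} has entries in $R^{-1}\mathbb Z\cap[-R,R]$. Note that $\log R=O(\log^\alpha n)$.

\paragraph{Models and their networks.} Let $g\le\log_2n$ be a power of two. Divide the columns into consecutive \emph{blocks} $J$ of size $g$, and put $m=n^2/g$. A \emph{model} is a matrix $\hat C\le C$ given in the form
\[
\hat C_{ij}=a_{iJ}+z_j\quad(j\in J),\qquad z=z(i,J)\in\mathbb R^J,
\]
where all numbers are moderate and each block uses at most $n^{1/10}$ \emph{profiles} $z$. For $g=1$, the matrix $C$ is itself a model.

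The network of a model has a vertex for each row, each column, and each profile used in each block. It has $m$ \emph{bulk edges}: the edge $e=(i,J)$ goes from row $i$ to $z_e=z(i,J)$ and costs $a_{iJ}$. It also has a set $E_0$ of at most $n^{1.1}$ auxiliary edges, going from each profile $z$ of $J$ to each $j\in J$ at cost $z_j$. The network is connected and acyclic. For an edge $e$ and a vector $y$ of vertex potentials, define
\[
\chi_e=\one_{\mathrm{tail}(e)}-\one_{\mathrm{head}(e)},\qquad s_e(y)=\mathrm{cost}(e)-\langle\chi_e,y\rangle .
\]
We call $s_e(y)$ the \emph{slack} of $e$. A \emph{flow} of mass $M$ is a vector $x\ge0$ with $\sum_ex_e\chi_e=b$, where $b$ equals $Mr$ on the rows, $-Mc$ on the columns, and zero elsewhere. Every flow satisfies $x_e\le M$ and
\begin{equation}\label{eq:identity}
\langle x,s(y)-s(y')\rangle=-\langle b,y-y'\rangle .
\end{equation}

A plan $X$ gives a flow by sending $MX_{ij}$ along $i\to z(i,J)\to j$, which at most doubles the size of the support. A flow gives a plan, with no larger support, by the north-west corner rule at each profile vertex. A pair $(u,v)$ gives the potentials
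\[
y_i=u_i,\qquad y_j=-v_j,\qquad y_z=\min_{j\in J}(z_j-v_j).
\]
Under these potentials the auxiliary slacks are nonnegative, and the slack of $(i,J)$ is $\min_{j\in J}(\hat C_{ij}-u_i-v_j)$. Conversely, we read $(u,v)$ from any $y$ by the first two formulas. The two slacks on the path from $i$ to $j$ always add up to $\hat C_{ij}-u_i-v_j$, so $\langle x,s(y)\rangle=M\gap_{\hat C}(X,u,v)$.

\paragraph{Two tools.} We apply the following results only to graphs with $O(n^{1.83})$ edges, where their subpolynomial overheads do no harm.

\begin{theorem}[{\cite{BCK23}}]\label{thm:flow}
A minimum-cost flow in a graph with $N$ edges and integer demands, capacities and costs of absolute value at most $Y$ can be computed deterministically in time $N^{1+o(1)}\log^2Y$.
\end{theorem}

For a vertex set $D$, write $h(D)=\langle h,\one_D\rangle$, and let $\mu(\partial D)$ be the total capacity of the edges with exactly one end in $D$.

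\begin{theorem}[Dynamic min-ratio cut, {\cite[Section 5]{BCK24}}]\label{thm:cut}
Consider a connected undirected graph with at most $N$ edges, capacities $\mu_e\in[1/R,R]$, a vertex vector $h\perp\one$ with $\|h\|_\infty\le R$, potentials $y$, and a threshold $\tau\in(0,1)$. Assume $\log R\le\log^{O(1)}N$. For some $\kappa=N^{o(1)}$, $\kappa\ge1$, there is a deterministic data structure with the following properties.
\begin{enumerate}
\item It supports edge insertions and deletions, changes of $h$ by multiples of $\chi_e$, and queries of entries of $y$.
\item After each update it returns numbers $G\le0<U$ and holds an implicit vertex set $D$ with
\[
G=h(D),\qquad U\ge\mu(\partial D),\qquad \frac GU\le\frac1\kappa\min_{D'}\frac{h(D')}{\mu(\partial D')}.
\]
\item For $0<\eta\le1/U$, the operation $\textsc{Toggle}(\eta)$ adds $\eta\one_D$ to $y$. It reports a set of edges that includes every $e$ for which $\mu_e\langle\chi_e,y\rangle$ has changed by at least $\tau$ since $e$ was inserted or last reported.
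\end{enumerate}
Initialization takes time $N^{1+o(1)}$. Each operation and each report takes amortized time $N^{o(1)}$, and $k$ toggles produce at most $N^{o(1)}k/\tau$ reports.
\end{theorem}

\section{Sampled Barrier Method}\label{sec:barrier}
This section shows how to halve the duality gap of a model in $O(m)$ operations. The method moves along a weighted central path in $T$ short stages. In each stage a typical sampled slack changes by a fraction $O(1/T)$, so its total relative movement is $O(1)$. An edge outside the sample is examined only when certain sampled slacks, or its own slack, have moved by a constant fraction. On average this happens $O(1)$ times. All other work takes place on a subgraph with at most $n^{1.83}$ edges.

\subsection{General setup}
Fix the parameters
\[
p=n^{-1/5},\quad T=\lceil n^{1/10}\rceil,\quad W=n^{1/4},\quad Q=\lceil12/p\rceil,\quad
\theta=\tfrac1{32},\quad\rho=\tfrac1{200},\quad\lambda=\tfrac1{1000}.
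\]
Draw two independent sets $S_1,S_2$ of pairs $(i,J)$, each containing every pair independently with probability $p$. Let $S=S_1\cup S_2$. The same sample is used for all models.

A triple $(X,u,v)$ is \emph{$\gamma$-balanced} for a matrix $\hat C$ if $X$ is a plan with at most $n^{1.82}$ nonzero entries, $(u,v)$ is a grid vector, $\hat C_{ij}-u_i-v_j\ge\gamma/n^3$ for all $i,j$, and
\begin{equation}\label{eq:balanced}
\Big(\sum_{j\in J}X_{ij}\Big)\min_{j\in J}\,(\hat C_{ij}-u_i-v_j)\ \ge\ \frac\gamma{|S|}\qquad\text{for all }(i,J)\in S .
\end{equation}
The input of the method is a model $\hat C$, a number $\gamma\in[\varepsilon/16,1]$, and a $\gamma$-balanced triple with $\gap_C(X,u,v)\le8\gamma$. We convert the triple into a flow $x^0$ of mass $M=W|S|/\gamma$ and potentials $y^0$. The target for the products $x_es_e$ in stage $t$ is the vector $\omega^t$ defined by
\begin{equation}\label{eq:targets}
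\sqrt{\omega^t}=\Big(1-\frac tT\Big)\sqrt{x^0s(y^0)}+\frac tT\sqrt W\,\one_S .
\end{equation}
By \eqref{eq:balanced} and $\hat C\le C$, we have $\omega^0\ge\omega^1\ge\dots\ge\omega^T=W\one_S$ and $\|\omega^0\|_1\le8W|S|$.

\paragraph{Certificates.} Collect the blocks into groups of $\lceil n^{2/5}\rceil$ consecutive blocks, the last group possibly being smaller. A \emph{cell} $\Gamma$ is the set of bulk edges with a given row and a given group. There are $O(n^{0.6})$ groups, each with $O(n^{0.5})$ profile vertices. Hence there are $O(n^{1.6})$ cells and $O(n^{1.6})$ pairs of profile vertices in a common group. For the current potentials and a power of two $\sigma$, let
\[
\Gamma_\sigma=\{e\in\Gamma:\ \sigma/2\le s_e<4\sigma\}.
\]
Each bulk edge of positive slack belongs to exactly three of these sets.

A \emph{certificate} issued to $e\in\Gamma$ consists of a \emph{scale}, which is the power of two $\sigma$ with $\sigma\le s_e<2\sigma$, and a \emph{leader} $f\in S_1\cap\Gamma_\sigma$. Since $e$ and $f$ have the same tail,
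\begin{equation}\label{eq:split}
s_e=s_f+(y_{z_e}-y_{z_f})+\text{constant}.
\end{equation}
We store the certificate in two doubly linked lists, which watch the two variable terms of \eqref{eq:split}. Their keys are computed at the time of issue:
\[
\text{leader list }\Big(f,\ \sigma,\ \Big\lfloor\frac{s_f}{\theta\sigma}\Big\rfloor\Big),\qquad
\text{pair list }\Big(z_e,\ z_f,\ \sigma,\ \Big\lfloor\frac{y_{z_e}-y_{z_f}}{\theta\sigma}\Big\rfloor\Big).
\]
The \emph{drift} of a list is the distance between the last entry of its key and the current value of the fraction inside the floor. Initially no edge has a certificate. A \emph{checkpoint} performs three steps, with deterministic tie-breaking.
\begin{enumerate}
\item[(C1)] Cancel all certificates in leader lists of drift at least $2$.
\item[(C2)] Cancel all remaining certificates in pair lists of drift at least $5$.
\item[(C3)] Visit each bulk edge that has no certificate, and let $\Gamma$ and $\sigma$ be its cell and scale. Issue a certificate if some $f\in S_1\cap\Gamma_\sigma$ leads fewer than $Q$ certificates of scale $\sigma$, using that $f$ as the leader.
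\end{enumerate}

Certificates do not change between checkpoints. Given a set $F$ of bulk edges, call an edge \emph{intact} if it has a certificate and neither it nor its leader belongs to $F$. Call it \emph{safe} if it is intact and its pair list contains an intact edge of $S_2$. All other bulk edges are \emph{unsafe}.

\paragraph{Descent.} Stage $t$ starts with a checkpoint at $\bar y=y^{t-1}$. Write $\bar s=s(\bar y)$, $\omega=\omega^t$ and $w_e=\max\{1,\omega_e\}$. During the stage we maintain a set $F\subseteq S$, initially empty, of sampled edges that have moved far. The \emph{active} edges are
\[
A=E_0\cup\supp(\omega)\cup\{\text{unsafe edges}\}.
\]
We have $S\subseteq A$. The graph $A$ is connected, because the ends of a safe edge are joined by a walk of three sampled edges.

Put $\xi=1/(8M)$. Let $\ell(s)=-\log s$ for $s\ge\xi$, and continue $\ell$ along its tangent for $s<\xi$, so that $\ell'(s)=-1/\max\{s,\xi\}$. For $e\in A$ define
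\[
\phi_e(s)=w_e\big(\ell(s)-\ell(\bar s_e)\big)+
\begin{cases}
\lambda W(s/\bar s_e-1)^2,& e\in S\setminus F,\\
\lambda W\rho^2,& e\in F,\\
0,& e\notin S .
\end{cases}
\]
The stage decreases the function
\[
\Psi=-\langle b,y-\bar y\rangle+\sum_{e\in A}\phi_e(s_e(y)).
\]
Each active edge keeps a recorded slack $\hat s_e$, initially $\bar s_e$. We run the data structure of Theorem~\ref{thm:cut} on $A$, with $N=n^{1.83}$, $\tau=\rho/(4\kappa)$ and
\[
\mu_e=\frac{\sqrt{w_e}}{\max\{\hat s_e,\xi\}},\qquad h=-b-\sum_{e\in A}\phi_e'(\hat s_e)\chi_e .
\]
Thus $h$ is the gradient of $\Psi$ evaluated at the recorded slacks. To \emph{refresh} $e$, we first set $\hat s_e=s_e(y)$. If $e\in S$ and $|\hat s_e/\bar s_e-1|\ge\rho$, we put $e$ in $F$. We then insert $e$ with its new capacity, delete its old copy if there is one, and update $h$. Algorithm~\ref{alg:halve} summarizes the method.

\begin{algorithm}[t]
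\caption{\textsc{Halve}$(\hat C,\gamma,X,u,v)$}\label{alg:halve}
\begin{algorithmic}
\STATE Convert $(X,u,v)$ into $(x^0,y^0)$ and define the targets by \eqref{eq:targets}.
\FOR{$t=1,\dots,T$}
\STATE Run a checkpoint at $y=y^{t-1}$. Set $F=\emptyset$ and initialize the data structure on $A$.
\WHILE{$G\le-U/(8\kappa)$}
\STATE Call $\textsc{Toggle}(\eta)$, where $\eta$ is the largest power of two not exceeding $\tau/U$.
\STATE Refresh the reported edges. Add the newly unsafe edges to $A$ and refresh those not previously active.
\ENDWHILE
\STATE Set $y^t=y$ and compute the flow $x^t$ of Lemma~\ref{lem:stage}.
\ENDFOR
\STATE \textbf{Output:} the triple obtained from $(x^T,y^T)$, with $y^T$ shifted so that $v_1=0$.
\end{algorithmic}
\end{algorithm}

\subsection{Complexity analysis---bounding the number of certificates}
Consider a certificate that is present after a checkpoint. Since its issue, the two variable terms of \eqref{eq:split} have changed by less than $3\theta\sigma$ and $6\theta\sigma$, respectively. Therefore
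\begin{equation}\label{eq:live}
e\in\Gamma_\sigma\qquad\text{and}\qquad\sigma/4<s_f<8\sigma .
\end{equation}
In particular, an edge leads certificates of at most five scales, and so at most $5Q$ certificates. The first lemma explains why safe edges can be ignored during a stage.

\begin{lemma}\label{lem:safe}
Suppose that $|s_f(y)/\bar s_f-1|\le2\rho$ for all $f\in S\setminus F$. Then every safe edge $e$, with a certificate of scale $\sigma$, satisfies $|s_e(y)-\bar s_e|\le\sigma/4\le\bar s_e/2$.
\end{lemma}
\begin{proof}
Let $f$ be the leader of $e$. Let $e'\in S_2$ be an intact edge in the same pair list, with leader $f'$. Put $\Delta=s(y)-\bar s$. By \eqref{eq:split}, $\Delta_e=\Delta_f+\Delta_{e'}-\Delta_{f'}$. The edges $f,e',f'$ lie in $S\setminus F$, and their slacks at $\bar y$ are below $8\sigma$ by \eqref{eq:live}. Hence $|\Delta_e|\le48\rho\sigma\le\sigma/4$. Finally, $\bar s_e\ge\sigma/2$ by \eqref{eq:live}.
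\end{proof}

The iterates depend on the sample, so we need estimates that hold for all possible iterates at once. Fix, before sampling, a family $\cM$ of at most $\exp(n^{1.5})$ models. A \emph{history} consists of a model in $\cM$, potentials $y^0$ obtained from a grid vector $(u,v)$, and potentials $y^1,\dots,y^t$ with $t\le T$, taken up to additive constants. We require that each $y^k-y^0$ is a grid vector and that all bulk slacks at $y^0,\dots,y^t$ lie in $[1/R,R]$. The number of histories is at most
\[
|\cM|\cdot R^{O(Tn^{1.1})}=\exp(O(n^{1.5})).
\]
A history and the set $S_1$ determine the outcome of the checkpoints at $y^0,\dots,y^t$. Define the movement of the sample along a history by
\[
\cV=\sum_{k=1}^t\sum_{e\in S}\delta_e^k,\qquad
\delta_e^k=\min\Big\{1,\ \Big|\frac{s_e(y^k)}{s_e(y^{k-1})}-1\Big|\Big\}.
\]

\begin{lemma}\label{lem:monitor}
With probability at least $1-e^{-n}$, we have $pm/2\le|S|\le3pm$ and every history has the following properties.
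\begin{enumerate}
\item[(a)] After the last checkpoint, for every set $F$ of at most $n^{1.605}$ bulk edges, there are $O(n^{1.81})$ unsafe edges.
\item[(b)] All checkpoints together take $O(m+\cV/p)$ operations.
\end{enumerate}
\end{lemma}
\begin{proof}
The estimate of $|S|$ is Chernoff's inequality. Put $H=n^{1.61}$. For a fixed set $Z$ of bulk edges and $l\in\{1,2\}$, we have $\mathbb E\,e^{-|Z\cap S_l|}\le e^{-p|Z|/2}$. By Markov's inequality,
\begin{equation}\label{eq:sample}
p|Z|\le2|Z\cap S_l|+4H
\end{equation}
fails with probability at most $e^{-2H}$. We impose \eqref{eq:sample} with $l=1$ on all unions of sets $\Gamma_\sigma$ at the end of a history. After conditioning on $S_1$, we impose it with $l=2$ on two kinds of sets:
\begin{itemize}
\item the set of edges cancelled in step (C2) of the last checkpoint of a history;
\item the set of intact edges in any union of pair lists at the end of a history, for any $F$ of size at most $n^{1.605}$.
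\end{itemize}
None of these sets depends on the sample against which it is tested. There are $O(n^{1.6}\log R)$ sets $\Gamma_\sigma$ to choose from. There are also $O(n^{1.6}\log R)$ nonempty pair lists, because their drifts are below $5$. The number of sets $F$ is $\exp(O(n^{1.605}\log n))$. Thus we impose at most $e^H$ inequalities, and they all hold with probability at least $1-e^{-H}$.

(a) Let $Z$ be the union of the sets $\Gamma_\sigma$ for which step (C3) failed on some edge of scale $\sigma$. It contains all edges without a certificate. In each of these sets, every member of $S_1\cap\Gamma_\sigma$ leads $Q$ certificates of scale $\sigma$. Their owners lie in $\Gamma_\sigma$ by \eqref{eq:live}, so $|\Gamma_\sigma|\ge Q|S_1\cap\Gamma_\sigma|$. Summing gives $3|Z|\ge Q|Z\cap S_1|$. Now \eqref{eq:sample} yields $p|Z|\le p|Z|/2+4H$, that is, $|Z|\le8H/p$.

At most $(5Q+1)|F|$ certified edges are not intact. The intact unsafe edges are exactly the intact edges of those pair lists that have no intact member in $S_2$. This set is disjoint from $S_2$, so \eqref{eq:sample} bounds its size by $4H/p$. The three counts add up to $O(n^{1.81})$.

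(b) If a certificate is cancelled in (C1), the slack of its leader has changed by more than $\theta\sigma$ since the issue. If it is cancelled in (C2), then by \eqref{eq:split} the slack of its owner has changed by more than $4\theta\sigma-3\theta\sigma$. In both cases the relative change exceeds $\theta/4$. The numbers $\delta^k$ of the edge concerned therefore sum to at least $\theta/8$ over the lifetime of the certificate.

An edge leads at most $5Q$ certificates at a time, so there are at most $40Q\cV/\theta$ cancellations in (C1). An edge owns at most one certificate at a time, so at most $8\cV/\theta$ cancellations in (C2) have their owner in $S_2$. Applying \eqref{eq:sample} at each checkpoint bounds the number of all cancellations in (C2) by $O((\cV+TH)/p)$. Hence $O(m+\cV/p+TH/p)$ certificates are issued.

We keep the lists in arrays, with the last entry of the key reduced modulo $16$. The drift bounds exclude collisions. At a checkpoint, $n^{1.8+o(1)}$ operations suffice to compute all drifts and to build, for each $\Gamma_\sigma$, a stack of the leaders that are not yet full. After that, each cancellation, issue or failed attempt takes $O(1)$ operations. There are at most $8H/p$ failed attempts per checkpoint. Since $TH/p=O(n^{1.91})=o(m)$, part (b) follows.
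\end{proof}

\subsection{Complexity analysis---bounding the number of descent steps}
Assume from now on that the event of Lemma~\ref{lem:monitor} holds and that $\hat C\in\cM$. Put
\[
B=W|S|/T^2=\Theta(n^{1.85}/g).
\]
We prove by induction on $t$ that $(\hat C,y^0,\dots,y^t)$ is a history, that $x^t$ is a flow, and that
\begin{equation}\label{eq:inv}
s(y^t)\ge0,\qquad x^ts(y^t)\ge\omega^t/2,\qquad
\big\|\sqrt{x^ts(y^t)}-\sqrt{\omega^t}\big\|^2\le B .
\end{equation}
We first note a consequence of \eqref{eq:inv}. The triangle inequality gives $\langle x^t,s(y^t)\rangle\le16W|S|\le16M$. Let $x^\circ$ be the flow of the plan $rc^\top$, so that $x^\circ_e\ge M\nu$ on every edge. By \eqref{eq:identity} and \eqref{eq:bounded},
\begin{equation}\label{eq:product}
\langle x^\circ,s(y^t)\rangle=\langle x^\circ,s(y^0)\rangle+\langle x^t,s(y^t)-s(y^0)\rangle\le25M .
\end{equation}
Hence all slacks at $y^t$ are at most $25/\nu$. The case $t=0$ of the induction now follows from the assumptions on the input. In the next two lemmas we assume the claim for $t-1$ and analyze stage $t$. Define
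\[
\cE=\rho^2|F|+\sum_{e\in S\setminus F}\big(s_e(y)/\bar s_e-1\big)^2 .
\]

\begin{lemma}\label{lem:descent}
Throughout the stage, $|A|\le n^{1.83}$, $\lambda W\cE\le52B$, and the hypothesis of Lemma~\ref{lem:safe} holds. The while loop ends after $n^{1.85+o(1)}$ operations, and its step sizes are multiples of $1/R$.
\end{lemma}
\begin{proof}
\emph{Upper bound for $\Psi$.} Before a toggle, $\mu_e|s_e-\hat s_e|\le\tau$ for all active edges. An active edge crossing $D$ has $\eta\mu_e\le\eta U\le\tau$. Thus $\mu_e|s_e-\hat s_e|\le2\tau$ during and after the toggle.

For $e\in S\setminus F$, \eqref{eq:inv} gives $\bar s_e\ge W/(2M)$, and $|\hat s_e/\bar s_e-1|<\rho$ by the refresh rule. Hence $\hat s_e\ge\xi$ and
\[
|s_e/\bar s_e-1|\le\rho+2\tau(1+\rho)\le2\rho .
\]
So Lemma~\ref{lem:safe} applies, and every edge outside $A$ has $s_e\ge\bar s_e/2$.

On the interval $\mu_e|s-\hat s_e|\le2\tau$, the function $\phi_e'$ is Lipschitz with constant at most
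\[
\big((1-2\tau)^{-2}+2\lambda(1+\rho)^2\big)\mu_e^2\le2\mu_e^2 .
\]
Therefore $|\phi_e'(s_e)-\phi_e'(\hat s_e)|\le4\tau\mu_e$ during a toggle, and the toggle changes $\Psi$ by at most
\[
\eta G+4\tau\eta U\le-\frac{\eta U}{10\kappa}\le-\frac{\tau}{20\kappa}.
\]
Putting an edge in $F$ increases neither $\Psi$ nor $\cE$. An edge that joins $A$ has $w_e=1$ and $s_e\ge\bar s_e/2$, so it adds at most $\log2$ to $\Psi$. Since $\Psi$ starts at zero, after $k$ toggles we have
\begin{equation}\label{eq:upper}
\Psi\le|A|-k\tau/(20\kappa).
\end{equation}

\emph{Lower bound for $\Psi$.} Consider the flow $\tilde x=(1-1/M)x^{t-1}+x^\circ/M$, and put $q=\tilde x\bar s$. Then $\nu\le\tilde x_e\le M$ and $q\ge\omega/4$. By \eqref{eq:product},
\[
\big\|\sqrt q-\sqrt{x^{t-1}\bar s}\big\|^2\le\|q-x^{t-1}\bar s\|_1=O(1).
\]
By \eqref{eq:targets}, $\|\sqrt{\omega^t}-\sqrt{\omega^{t-1}}\|^2\le8B$. Together with \eqref{eq:inv}, these estimates give
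\begin{equation}\label{eq:start}
\|\sqrt q-\sqrt\omega\|^2\le17B .
\end{equation}
Let $\psi_e(s)=\tilde x_es+w_e\ell(s)$. Applying \eqref{eq:identity} to $\tilde x$, we obtain
\[
\Psi=\lambda W\cE+\sum_{e\in A}\big(\psi_e(s_e)-\psi_e(\bar s_e)\big)+\sum_{e\notin A}\tilde x_e(s_e-\bar s_e).
\]
The convex function $\psi_e$ attains its minimum $\psi_e^*$ at $w_e/\tilde x_e>\xi$. There are three kinds of edges.
\begin{itemize}
\item If $e\notin A$, then $\omega_e=0$ and $s_e\ge0$. Its term is at least $-q_e=-(\sqrt{q_e}-\sqrt{\omega_e})^2$.
\item If $\omega_e\ge1$, then $\bar s_e\ge1/(4M)>\xi$. Use the inequality $\zeta-1-\log\zeta\le3(\sqrt\zeta-1)^2$, valid for $\zeta\ge1/4$, with $\zeta=q_e/\omega_e$. It gives $\psi_e(\bar s_e)-\psi_e^*\le3(\sqrt{q_e}-\sqrt{\omega_e})^2$.
\item If $e\in A$ and $\omega_e<1$, then $w_e=1$ and $\ell(\bar s_e)\le\ell(0)=1-\log\xi$. Hence
\[
\psi_e(\bar s_e)-\psi_e^*\le q_e+\log\frac1{\xi\nu}\le2(\sqrt{q_e}-\sqrt{\omega_e})^2+O(\log(n/\varepsilon)).
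\]
\end{itemize}
Combine these bounds with \eqref{eq:upper} and \eqref{eq:start}. As long as $|A|\le n^{1.83}$, we get
\begin{equation}\label{eq:energy}
\lambda W\cE+\sum_{e\in A}\big(\psi_e(s_e)-\psi_e^*\big)+\frac{k\tau}{20\kappa}
\ \le\ 51B+O\big(|A|\log(n/\varepsilon)\big)\ \le\ 52B .
\end{equation}

\emph{The size of $A$.} We have $|\supp(\omega)|\le2n^{1.82}$. By Lemma~\ref{lem:monitor}(a), it follows that $|A|\le n^{1.83}$ whenever $|F|\le n^{1.605}$. This is the case initially. If it is the case before a toggle, then \eqref{eq:energy} holds just after that toggle. The refreshes do not increase $\cE$, so the enlarged set $F$ satisfies
\[
|F|\le\cE/\rho^2=O(B/W)=O(n^{1.6}).
\]
Thus the bound on $|A|$ persists, and so does \eqref{eq:energy}.

\emph{Magnitudes and running time.} The slope of $\psi_e$ is at most $-7M$ for $s\le0$ and at least $\nu/2$ for $s\ge2w_e/\nu$. By \eqref{eq:energy}, all active slacks are therefore moderate. So are $\mu_e$, $1/\mu_e$ and $\|h\|_1$, as Theorem~\ref{thm:cut} requires. At a toggle $U\le8\kappa\|h\|_1$, so the power of two $\eta$ is at least $1/R$.

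By \eqref{eq:energy} there are $O(\kappa^2B)$ toggles, and hence $Bn^{o(1)}$ reports. To maintain $A$, we keep the number of intact $S_2$-edges in each pair list. When an edge joins $F$, we visit it and the at most $5Q$ edges that it leads, and update these counters. When a counter is zero, we visit its list once. This takes $O(n^{1.83})$ operations in the stage, including initialization.
\end{proof}

The stopping rule of the loop yields a flow that is close to the new target.

\begin{lemma}\label{lem:stage}
At the end of the stage, a flow $x^t$ supported on $A$ and satisfying \eqref{eq:inv} can be computed in $n^{1.83+o(1)}$ operations. All slacks at $y^t$ are at least $\gamma/n^3$, the sequence $(\hat C,y^0,\dots,y^t)$ is a history, and $\sum_{e\in S}\delta_e^t=O(|S|/T)$.
\end{lemma}
\begin{proof}
When the loop stops, every vertex set $D$ has $h(D)\ge-\mu(\partial D)/8$. Applying this also to the complement gives $|h(D)|\le\mu(\partial D)/8$. By the max-flow min-cut theorem, there is a signed vector $x'$ on $A$ with $\sum_ex'_e\chi_e=-h$ and $|x'|\le\mu/8$.

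We compute such a vector with $|x'|\le\mu/5$. Let $\zeta=n^{-5}\min_e\mu_e$. Routing at most $n^2\zeta$ on each edge of a spanning tree makes all demands multiples of $\zeta$. The remaining demands can be routed within the capacities $\mu/6$ rounded down to multiples of $\zeta$, and Theorem~\ref{thm:flow} finds such a routing.

Set $x_e=-\phi_e'(\hat s_e)+x'_e$ on $A$, and $x_e=0$ elsewhere. Then $\sum_ex_e\chi_e=b$. For an active edge we have
\[
|x_e+\phi_e'(s_e)|\le(\tfrac15+2\tau)\mu_e,\qquad \mu_e\max\{s_e,\xi\}\le(1+\tau)\sqrt{w_e}.
\]
Put $d_e=|s_e/\bar s_e-1|\le2\rho$ for $e\in S\setminus F$, and $d_e=0$ otherwise. It follows that
\begin{equation}\label{eq:central}
\big|x_e\max\{s_e,\xi\}-w_e\big|\le\tfrac14\sqrt{w_e}+3\lambda Wd_e\le\tfrac12w_e .
\end{equation}
In particular $x\ge0$, so $x$ is a flow and $x_e\le M$. Then \eqref{eq:central} forces $\max\{s_e,\xi\}\ge1/(2M)>\xi$. Hence every active edge has $s_e>\xi$ and $w_e/2\le x_es_e\le3w_e/2$.

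An edge $e\notin A$ is safe. If its certificate has scale $\sigma$ and leader $f$, then Lemma~\ref{lem:safe} and \eqref{eq:live} give $s_e\ge\sigma/4\ge\bar s_f/32\ge\xi/32$. Since $\xi/32\ge\gamma/n^3$, we have the lower bound on all slacks and the first two parts of \eqref{eq:inv}.

For the third part, if $\omega_e\ge1$, then \eqref{eq:central} gives
\[
(\sqrt{x_es_e}-\sqrt{\omega_e})^2\le\frac{(x_es_e-w_e)^2}{w_e}\le\frac18+18\lambda^2Wd_e^2 .
\]
Every other active edge contributes at most $3/2$, and inactive edges contribute nothing. By Lemma~\ref{lem:descent}, the total is at most
\[
2|A|+18\lambda^2W\cE\le2|A|+936\lambda B\le B .
\]

By \eqref{eq:product} the slacks at $y^t$ are moderate. The network is connected, so $y^t-y^0$ is moderate up to an additive constant. Its entries are multiples of $1/R$, and so we have a history. Finally,
\[
\sum_{e\in S}(\delta_e^t)^2\le\cE/\rho^2=O(|S|/T^2),
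\]
and the Cauchy--Schwarz inequality gives the last claim.
\end{proof}

The induction is complete, and we can state the guarantee of Algorithm~\ref{alg:halve}.

\begin{theorem}\label{thm:halve}
Let $\cM$ be a family of at most $\exp(n^{1.5})$ models with block size $g$, fixed before sampling. With probability at least $1-e^{-n}$, the following holds for all $\hat C\in\cM$ and all $\gamma\in[\varepsilon/16,1]$. Given any triple that is $\gamma$-balanced for $\hat C$ and has $\gap_C\le8\gamma$, Algorithm~\ref{alg:halve} returns a triple that is $(\gamma/2)$-balanced for $\hat C$ and has $\gap_{\hat C}\le2\gamma$. It uses $O(n^2/g)$ operations.
\end{theorem}
\begin{proof}
Since $\omega^T=W\one_S$, \eqref{eq:inv} gives $x^T_es_e(y^T)\ge W/2$ on $S$ and
\[
\langle x^T,s(y^T)\rangle\le\big(\sqrt{W|S|}+\sqrt B\big)^2\le2W|S| .
\]
For $j\in J$, the number $\hat C_{ij}-u_i-v_j$ is at least the slack of $(i,J)$, which is at least $\gamma/n^3$. Dividing the two estimates by $M$ therefore gives \eqref{eq:balanced} with $\gamma/2$, as well as the bound on the gap. The flow $x^T$ has at most $|S|+|E_0|+O(n^{1.81})\le n^{1.82}$ nonzero entries. The shifted pair $(u,v)$ is moderate and has entries in $R^{-1}\mathbb Z$, so it is a grid vector.

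Lemma~\ref{lem:stage} gives $\cV=O(|S|)=O(pm)$. By Lemma~\ref{lem:monitor}(b), the checkpoints take $O(m)$ operations. Everything else takes $Tn^{1.85+o(1)}=n^{1.95+o(1)}=o(m)$ operations.
\end{proof}

\begin{remark}\rm
Several ingredients come from earlier work. Following targets in square-root coordinates is the approach of Jansen, Roos, Terlaky and Vial~\cite{JRTV}. Descent along approximate min-ratio directions with lazily updated gradients is due to~\cite{CKL}, and its cut version to~\cite{BCK24}. The sampling argument is in the spirit of Clarkson~\cite{Clarkson}, and the three-edge paths resemble the spanners of Baswana and Sen~\cite{BS}. The closest work is~\cite{BLN}, which also updates a slack only after it has moved. There the movement is detected by dynamic expander decompositions, at a polylogarithmic cost per edge. The certificates above replace this cost by a constant.
\end{remark}

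\section{Multilevel Compression}\label{sec:compress}
It remains to supply models with large blocks. Introducing a vertex for each recurring pattern of a block is the compression idea of Feder and Motwani~\cite{FM}, a relative of the Four Russians method~\cite{ADKF}. It requires entries with few bits. As in cost scaling~\cite{Gabow}, we obtain such entries by rounding the current reduced costs. A coarse rounding stays useful for only a few calls to \textsc{Halve}, and recomputing it from $C$ each time would be too expensive. We therefore keep a chain of roundings and rebuild each from the preceding one.

\subsection{Properties of the compressed costs}
Let $P=\lceil\log_2\log_2n\rceil$. For an integer $K$ chosen below and $1\le k\le K$, put
\[
P_k=2^{K-k}P,\qquad\beta_k=\frac{2^{-P_k}}{20P}.
\]
For $0\le d<1/R$, let $\rd_k(d)=0$. For $1/R\le d\le R$, let $\rd_k(d)$ be $d$ truncated to its $\lceil\log_2(4/\beta_k)\rceil$ leading binary digits. Then
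\begin{equation}\label{eq:round}
0\le d-\rd_k(d)\le\beta_kd/2+1/R .
\end{equation}
The map $\rd_k$ takes $O(\beta_k^{-1}\log R)\le2^{\alpha'P_k}$ values, for a constant $\alpha'\ge1$ that depends only on $\alpha$. Let $g=2^K$ be the largest power of two with $\alpha'gP\le\frac1{10}\log_2n$. Then
\[
g=\Theta(\log n/\log\log n),\qquad K\le P .
\]
A \emph{code} of level $k$ is a vector of $2^k$ values of $\rd_k$. There are at most $2^{\alpha'gP}\le n^{1/10}$ such codes, and we store a code by its index.

We maintain matrices $C=C^{(0)}\ge C^{(1)}\ge\dots\ge C^{(K)}$. Level $k$ uses consecutive blocks $J$ of $2^k$ columns and is stored in the form
\[
C^{(k)}_{ij}=a_{iJ}+\pi_j+v^{(k)}_j\qquad(j\in J).
\]
Here $\pi=\pi(i,J)$ is a code of level $k$, and $v^{(k)}$ is the vector $v$ at the time the level was built. At level $0$ we take $\pi=0$ and $v^{(0)}=0$. The top level $C^{(K)}$ is a model with profiles $z=\pi+v^{(K)}$.

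\begin{lemma}\label{lem:build}
Let $(u,v)$ be a moderate pair that is feasible for $C^{(k-1)}$ and has value at least $-8$. In $O(n^2/2^k)$ operations we can build $C^{(k)}$ from $C^{(k-1)}$ and $v$ so that
\begin{equation}\label{eq:error}
0\le C^{(k-1)}_{ij}-C^{(k)}_{ij}\le\beta_k(C_{ij}-u_i-v_j)+2/R .
\end{equation}
Moreover, $\min_{j\in J}(C^{(k)}_{ij}-v_j)=\min_{j\in J}(C^{(k-1)}_{ij}-v_j)$ for every row $i$ and every block $J$ of level $k$.
\end{lemma}
\begin{proof}
Fix a row $i$ and a block $J$ with halves $J_1,J_2$. For $l=1,2$ and $j\in J_l$, put
\[
a_l=\min_{j'\in J_l}\big(C^{(k-1)}_{ij'}-v_{j'}\big),\qquad d_j=C^{(k-1)}_{ij}-v_j-a_l .
\]
Define $v^{(k)}=v$, $a_{iJ}=\min\{a_1,a_2\}$ and
\[
\pi_j=\rd_k\big(d_j+\rd_k(a_l-a_{iJ})\big).
\]
Without rounding, $\pi_j$ would equal $C^{(k-1)}_{ij}-v_j-a_{iJ}$. Since $a_{iJ}\ge u_i$, this number lies between $0$ and $C_{ij}-u_i-v_j$. By \eqref{eq:bounded}, all the numbers involved are moderate. Two applications of \eqref{eq:round} give \eqref{eq:error}. The minimum is preserved because $\pi\ge0$ and $\pi$ vanishes at a minimizing column.

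For the running time, observe that $a_l-a_{iJ_l}$ and the vector $(d_j)_{j\in J_l}$ depend on $i$ only through the code $\pi(i,J_l)$. We tabulate them for every half-block and every code. The new code then depends only on $J$, the two old codes, and the two numbers $\rd_k(a_l-a_{iJ})$. There are at most $n^{1.3}$ such combinations, and we compute each once and store the result. The tables take $n^{1.3+o(1)}$ operations, and each pair $(i,J)$ takes $O(1)$ further operations.
\end{proof}

The next lemma provides a starting point.

\begin{lemma}\label{lem:init}
If $0<|S|\le3pm$, a triple that is $1$-balanced for $C$ and has $\gap_C\le8$ can be computed in $O(n^2)$ operations.
\end{lemma}
\begin{proof}
Let $n_i$ and $n_J$ be the numbers of sampled pairs in row $i$ and in block $J$, and let $c_J=\sum_{j\in J}c_j$. Give each $(i,J)\in S$ the mass $\min\{r_i/n_i,\,c_J/n_J\}$, divided among $j\in J$ in proportion to $c_j$. No marginal is exceeded, so the north-west corner rule completes this to a plan with at most $g|S|+2n\le n^{1.82}$ nonzero entries. Set
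\[
u_i=-1-\Big\lceil\frac{n_i}{|S|r_i}\Big\rceil,\qquad v_j=-\Big\lceil\frac{n_J}{|S|c_J}\Big\rceil\quad(j\in J).
\]
These are moderate integers, and $C_{ij}-u_i-v_j\ge1+(n_i/r_i+n_J/c_J)/|S|$. This gives \eqref{eq:balanced} with $\gamma=1$. The value of $(u,v)$ is at least $-5$, so the gap is at most $6$.
\end{proof}

\begin{algorithm}[t]
\caption{Approximating OT by Algorithm~\ref{alg:halve}}\label{alg:main}
\begin{algorithmic}
\STATE \textbf{Step 1:} Replace $(r,c)$ by $(1-\varepsilon/8)(r,c)+(\varepsilon/(8n))(\one,\one)$.
\STATE \textbf{Step 2:} Draw $S_1,S_2$ and compute the triple $(X,u,v)$ of Lemma~\ref{lem:init}.
\STATE \textbf{Step 3:} Run the following phases.
\FOR{$t=0,\dots,L-1$}
\STATE For $k=1,\dots,K$ in this order, rebuild $C^{(k)}$ by Lemma~\ref{lem:build} if $P_k$ divides $t$.
\STATE Set $(X,u,v)=\textsc{Halve}(C^{(K)},2^{-t},X,u,v)$.
\ENDFOR
\STATE \textbf{Step 4:} Scale down the rows, and then the columns, of $X$ that exceed the original marginals. Add the missing mass by the north-west corner rule.
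\STATE \textbf{Output:} the resulting plan $\hat X$.
\end{algorithmic}
\end{algorithm}

\subsection{Complexity analysis for approximating OT}
Algorithm~\ref{alg:main} combines the two parts. Its first step is the smoothing of the marginals used in~\cite{DGK,LHJ}, and its last step is a sparse form of the rounding in~\cite{AWR}.

\begin{theorem}\label{thm:main}
Let $0<\varepsilon\le\|C\|_\infty$ and $L\le(\log n)^\alpha$ for a fixed $\alpha$. With probability at least $1-e^{-n}$, Algorithm~\ref{alg:main} returns a plan $\hat X$ with marginals $r,c$ and $\langle C,\hat X\rangle\le\OPT+\varepsilon$ in
\[
O\Big(n^2+n^2\,\frac{\log(\|C\|_\infty/\varepsilon)\,\log\log n}{\log n}\Big)
\]
operations. The plan has $O(n^{1.82})$ nonzero entries.
\end{theorem}
\begin{proof}
The model $C^{(K)}$ is determined by $C$ and the grid vectors $v^{(1)},\dots,v^{(K)}$. Let $\cM$ consist of all models obtainable in this way. This family does not depend on the sample and has $\exp(n^{1+o(1)})$ members, so Theorem~\ref{thm:halve} applies.

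We first work with the smoothed marginals. We claim that when phase $t$ begins, the triple has $\gap_C\le8\gamma$ and is $\gamma$-balanced for the current $C^{(K)}$, where $\gamma=2^{-t}$. For $t=0$ we read $C$ in place of $C^{(K)}$, and the claim is Lemma~\ref{lem:init}.

Assume the claim up to phase $t$. Since $P_{k+1}$ divides $P_k$, the levels rebuilt in this phase, if any, are $k,k+1,\dots,K$ for some $k$. By Lemma~\ref{lem:build}, the new $C^{(K)}$ has the same block minima of reduced costs as $C^{(k-1)}$. These are at least the minima for the old $C^{(K)}$, so the triple is still $\gamma$-balanced. Theorem~\ref{thm:halve} returns a $(\gamma/2)$-balanced triple $(X',u',v')$ whose gap for $C^{(K)}$ is at most $2\gamma$.

We must bound the rounding error $\Delta=\langle C-C^{(K)},X'\rangle$. The pair $(u',v')$ is feasible for $C$, so
\[
\langle C,X'\rangle\le\OPT+2\gamma+\Delta .
\]
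Each level $k$ was built from the current level $k-1$, fewer than $P_k$ phases ago. The dual pair used at that time had value at least $\OPT-8\cdot2^{P_k}\gamma$. Multiplying \eqref{eq:error} by $X'_{ij}$ and summing over $i,j,k$ gives
\[
\Delta\le\sum_{k=1}^K\Big(\beta_k\big(\Delta+10\cdot2^{P_k}\gamma\big)+\frac2R\Big)
\le\frac\Delta{20}+\frac\gamma2+\frac{2K}R .
\]
Since $2K/R\le\gamma/4$, we obtain $\Delta\le\gamma$. Hence $\gap_C(X',u',v')\le3\gamma\le8(\gamma/2)$, which proves the claim for $t+1$.

After Step 3 the gap is at most $8\cdot2^{-L}\le\varepsilon/2$. Mixing an optimal plan with the uniform plan shows that Step 1 raises the optimum by at most $\varepsilon/8$. In Step 4, each of the two scalings removes mass at most $\varepsilon/8$, so restoring the mass costs at most $\varepsilon/4$. Thus $\hat X$ is $\varepsilon$-approximate for the original marginals. Step 4 adds at most $2n$ nonzero entries.

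The calls to \textsc{Halve} take $O(Ln^2/g)$ operations. Since $2^kP_k=gP$ and $K\le P$, the rebuilding takes
\[
\sum_{k=1}^K\Big(1+\frac L{P_k}\Big)O\Big(\frac{n^2}{2^k}\Big)
=O\Big(n^2+\frac{KLn^2}{gP}\Big)=O\Big(n^2+\frac{Ln^2}g\Big)
\]
operations. The other steps take $O(n^2)$. Substituting $g=\Theta(\log n/\log\log n)$ finishes the proof.
\end{proof}

\subsection{Exact solutions and a lower bound}
Because the output is sparse, it can be turned into an exact solution when the data are integral. The factor $\log\log n$ disappears when the costs need no rounding.

\begin{corollary}\label{cor:exact}
Each of the following holds with probability at least $1-e^{-n}$.
\begin{enumerate}
\item[(a)] If $C$ has $O(1)$ distinct entries, an $\varepsilon$-approximate plan can be computed in $O(n^2+n^2L/\log n)$ operations.
\item[(b)] An $n\times n$ transportation problem with nonnegative integer supplies, demands and costs bounded by $n^{O(1)}$ can be solved exactly in $O(n^2\log\log n)$ operations. If the costs take $O(1)$ values, $O(n^2)$ operations suffice.
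\item[(c)] A maximum matching in a bipartite graph with $n$ vertices on each side can be computed in $O(n^2)$ operations.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) For a suitable $g=\Theta(\log n)$, the matrix $C$ is itself a model, with $a_{iJ}=0$ and $z(i,J)=(C_{ij})_{j\in J}$. This representation is found in $O(n^2)$ operations. Run Algorithm~\ref{alg:main} with this model in every phase.

(b) Let $\Sigma$ be the total supply. Normalize the marginals and apply Theorem~\ref{thm:main}, or part (a), with $\varepsilon=1/(2\Sigma)$. Restrict the original problem to the support of the output. The optimum of the restricted problem is an integer within $1/2$ of the true optimum, so the two are equal. Theorem~\ref{thm:flow} solves the restricted problem in $n^{1.82+o(1)}$ operations.

(c) Apply (b) with unit supplies and demands, cost $0$ on edges, and cost $1$ on non-edges.
\end{proof}

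For completeness, we include the standard argument that a constant fraction of $C$ must be read, even if the plan may be returned in sparse form.

\begin{proposition}\label{prop:lower}
Suppose that an algorithm returns a $(1/10)$-approximate plan with probability at least $2/3$ for every $C\in\{0,1\}^{n\times n}$. Then it reads more than $n^2/400$ entries of $C$ in the worst case.
\end{proposition}
\begin{proof}
Take uniform marginals. Give each row a single zero, in an independent and uniformly random column. Matching each column that contains a zero to one such row shows that $\mathbb E\,\OPT\le(1-1/n)^n\le1/e$. The output therefore has expected cost at most $1/e+1/10+1/3<0.81$.

Suppose that the algorithm reads at most $n^2/400$ entries. At most $n/20$ rows are read more than $n/20$ times. The first $n/20$ reads of a row find its zero with probability at most $1/20$. In each remaining row, the zero is uniformly distributed over at least $n/2$ unread positions. So the expected mass placed on zeros is at most $1/10+2/n$, and the expected cost is at least $0.9-2/n$. This is a contradiction.
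\end{proof}

\section{Discussion}\label{sec:discussion}
We have shown that the complexity of $\varepsilon$-approximate OT is $\Theta(n^2)$ whenever $n^{-O(1/\log\log n)}\le\varepsilon/\|C\|_\infty\le1/10$. At inverse-polynomial accuracy it is $\Theta(n^2)$ for costs with a bounded number of values, and at most $O(n^2\log\log n)$ for arbitrary costs. These results are asymptotic. The constants and lower-order terms are large, and we make no claim that the method competes with the Sinkhorn or Greenkhorn algorithms in practice.

The main open question is whether $O(n^2)$ operations suffice for arbitrary costs at inverse-polynomial accuracy. Our proof loses the factor $\log\log n$ in two places: a rounded reduced cost needs about that many bits for its exponent, and the chain of roundings has about that many levels. Theorem~\ref{thm:halve} itself has no such loss. It would also be interesting to remove the randomization, and to lift the assumption $L\le(\log n)^\alpha$, which we need in order to apply Theorem~\ref{thm:cut} and to keep the exponents short.

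\end{document}
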